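# Linear response on an open set of dissipative discontinuous hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study discontinuous, area-contracting perturbations of a nonlinear area-preserving Anosov diffeomorphism of the two-torus. Their physical measures are singular. We prove that all sufficiently small perturbations of this kind have linear response, with no exceptional parameters, and that the derivative is continuous. The main step is exponential conditional mixing: the slice of the physical measure along the discontinuity returns to equilibrium exponentially fast.

## 1. Introduction

A family of maps $f_t$ with physical measures $\mu_t$ has *linear response* if $t\mapsto\mu_t(\varphi)$ is differentiable for smooth $\varphi$. Ruelle [Ru97] proved this for smooth hyperbolic attractors. For piecewise expanding interval maps it typically fails [BS08, LS18], although a cusp can restore it [BG24].

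For piecewise hyperbolic surface maps, the general theory gives Hölder dependence [DL08]. Differentiability is known at certain maps with a smooth invariant density. One example is the Lorentz gas at zero field [CELS93]. Others appear in the work of Canestrari [C24], from which this paper starts; see also [C26]. That work leaves open the case of a singular physical measure.

Following ideas of Ruelle [Ru18], Wormell isolated the obstacle. A perturbation creates mass along the image of the discontinuity, distributed like a fractal slice of the physical measure. This slice has to equidistribute under iteration. Wormell called this property *conditional mixing* and proved it for certain baker's maps with linear expansion [W22a]. In [W22b] she showed that a conjectural version of it makes the response series of Lozi maps converge.

We prove exponential conditional mixing and linear response for **every** map in an open set of dissipative discontinuous maps. To our knowledge, no such open set was known. For example, let
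$$
f_t(x,y)=\big(X+y,\;X+(2-t)y\big)\bmod 1,\qquad X=x+a\sin^3(2\pi y),\quad y\in[0,1]. \tag{1.1}
$$
For $a=0$ this is the family of [C24], where differentiability is proved at $t=0$. We show that for each small $a\neq0$ the response is $C^1$ on a whole interval $0<t<t_0$, on which every $\mu_t$ is singular.

The mechanism is as follows. Along the discontinuity, the slice is a pattern determined by the past, while $\varphi\circ f^n$ is a pattern determined by the future. A counting argument shows that, at some magnification, the local pictures of this pair form clusters of close but distinct pictures. Within a cluster we superpose the past patterns by holonomy. The future patterns then become translates of one another. Dissipation makes the stable and unstable holonomies rough at different rates, so these translations are rarely small. Finally, distant translates are almost orthogonal, by the sum-product theorem.

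Several ingredients are borrowed. The comparison of nearby points that drift apart in one factor is Ratner's [Ra83], and its quantitative use through Cauchy–Schwarz follows Venkatesh [V10]. The problem is a nonlinear relative of those in [H95, LMW22]. The application of Bourgain's theorem [B10] to conditionally independent blocks comes from [BD17]. Roughness of invariant bundles is used as a source of cancellation in [TZ23, L25]. The norms of Section 3 simplify those of [DL08].

Section 2 states the results and Section 3 collects estimates on standard curves. Section 4 derives linear response from conditional mixing, and Section 5 treats (1.1). Conditional mixing is proved in Section 6.

Throughout, the constants $C,c>0$ and those implicit in $\asymp$ depend only on the unperturbed map and the discontinuity curve. The constants implicit in $\lesssim$ and $O(\cdot)$, and the rate $\vartheta\in(0,1)$, may also depend on the perturbed map, locally uniformly. All of them may change from line to line.

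## 2. Setting and results

Fix linear coordinates $(u,v)$ on $\mathbb R^2$, with basis $e_u,e_v$, and cones $\mathcal C^u=\{|dv|\le|du|/2\}$ and $\mathcal C^s=\{|du|\le|dv|/2\}$. Let $f_0$ be a $C^\infty$ diffeomorphism of $\mathbb T^2$ preserving the area form. Let $S\subset\mathbb T^2$ be a smooth simple closed curve. We assume the following.

**(H1)** $Df_0$ maps $\mathcal C^u$ strictly into itself, and multiplies the $u$-component of its vectors by more than $\lambda$, where $\lambda>2$. The same holds for $Df_0^{-1}$, $\mathcal C^s$ and $v$.

**(H2)** The tangent lines of $S$ lie outside both cones. They are mapped into the interior of $\mathcal C^u$ by $Df_0$, and into the interior of $\mathcal C^s$ by $Df_0^{-1}$.

**(H3)** Some periodic point $p$ has nonzero first Birkhoff invariant. That is, in smooth coordinates whose axes are the invariant manifolds of $p$, the return map is
$$
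(X,Y)\mapsto(\lambda_pX+a_pX^2Y,\ \lambda_p^{-1}Y+a_p'XY^2)+O\big((|X|+|Y|)^4\big),\qquad a_p\ne0 .
$$
Area preservation then gives $a_p'\ne0$.

Let $M$ be the closed annulus obtained by cutting $\mathbb T^2$ along $S$. Let $\mathcal D$ be the set of $C^\infty$ embeddings $f:M\to\mathbb T^2$ with $|\det Df|<1$. It is open, and its closure contains $f_0$. We regard $f\in\mathcal D$ as a map of the torus, discontinuous along $S$. We call $\mathbb T^2\setminus f(M)$ the *gap*. The transfer operator is $\mathcal Lh=(h/|\det Df|)\circ f^{-1}$, extended by zero to the gap, and we set $h_m=\mathcal L^m1$.

There is a $C^7$ neighborhood $\mathcal N$ of $f_0$ such that both theorems below hold on $\mathcal U=\mathcal N\cap\mathcal D$.

**Theorem 2.1 (Linear response).** *For every $f\in\mathcal U$, the measures $h_m\,dp$ converge weakly to a physical measure $\mu_f$, which is singular. For every smooth family $f_t$ in $\mathcal U$ and every $\varphi\in C^1(\mathbb T^2)$, the function $t\mapsto\mu_{f_t}(\varphi)$ is $C^1$, and*
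$$
\frac{d}{dt}\mu_{f_t}(\varphi)=\sum_{n\ge0}\frac{\partial}{\partial t'}\Big|_{t'=t}\mu_{f_t}\big(\varphi\circ f_t^n\circ f_{t'}\big).
$$
*The series converges exponentially fast.*

**Theorem 2.2 (Conditional mixing).** *For every $f\in\mathcal U$, every arc $\Gamma\subset\partial M$ and all $n,m\ge0$,*
$$
\Big|\int_\Gamma\big(\varphi\circ f^n-\mu_f(\varphi)\big)\,h_m\Big|\lesssim\vartheta^n\|\varphi\|_{C^1}.
$$

Here the integral is with respect to arclength. By Lemma 3.2, the measures $h_m|_S$ converge as $m\to\infty$. Their limit is the slice of $\mu_f$ along $S$.

Assumptions (H1) and (H2) give hyperbolicity and transversality, and ensure that expansion beats cutting. Assumption (H3) says that $f_0$ is nonlinear. By [HK90] it fails only when $f_0$ is smoothly conjugate to a linear automorphism; we do not use this fact. There is no condition on the direction of the perturbation. The proof does need nonlinearity and weak dissipation, so it covers neither Lozi maps nor the case $a=0$ of (1.1).

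## 3. Standard curves

Let $\varepsilon\in(0,1/100]$ and $\alpha=1-\varepsilon$. We fix $\varepsilon$ at the very end, and $\mathcal N$ shrinks accordingly. Implicit constants and $\vartheta$ may depend on $\varepsilon$, but $C$ and $c$ do not.

A *$u$-graph* is a graph $v=g(u)$ over an interval, with $|g'|\le1/2$ and $|g^{(j)}|\le B_j$ for $2\le j\le6$. Its length is measured in $u$. Up to lower order terms, the graph transform multiplies $g^{(j)}$ by a factor smaller than $1/2$. We can therefore choose the $B_j$ so that the class is invariant and contains the arcs of $f(\partial M)$.

A *$u$-curve* is a parametrized $u$-graph $z$ with positive *speed* $(u\circ z)'$. We require the logarithm of the speed, as a function of $u$, to have derivatives of orders $1,\dots,5$ bounded by $C$. Such bounds persist uniformly under iteration (bounded distortion). So do bounds on higher derivatives, with constants depending on $f$. We define $s$-graphs and $s$-curves by exchanging $u$ with $v$ and $f$ with $f^{-1}$.

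Choose $r_0$ so that a $u$-graph of length at most $r_0$ meets $S$ at most once, and an $s$-graph of that length meets the gap in at most one arc. Let $z:I\to\mathbb T^2$ be a $u$-curve with speed $\asymp1$ and $|I|\le1$. We divide $I$ into *pieces of generation $n$* by successively cutting at the discontinuities. We also subdivide every image longer than $r_0$ into arcs of length in $[r_0/2,r_0]$. For $s$-curves, a part falling in the gap becomes a *dead* piece, which has no descendants.

Let $s_J$ be the least speed of $f^n\circ z$ on a piece $J$ of generation $n$. Stopping as soon as $s_J\ge s$, or at death, gives a partition $\mathcal P(s)$. Its live pieces have speed $\asymp s$. Define $\kappa>0$ by $\lambda^{1-\kappa}=2$.

**Lemma 3.1 (Growth).** *(a) In each generation, $\sum_J1/s_J\le C$.*

*(b) For $s\ge1$, the pieces of $\mathcal P(s)$ and all their ancestors number at most $C(s^{1-\kappa}+s|I|)$.*

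*Proof.* Call a piece long if its image has length at least $r_0/2$. A piece has at most $2^j$ live descendants $j$ generations later that are reached without passing through a long piece. Their speeds are larger by a factor at least $\lambda^j$. Long pieces satisfy $1/s_J\le C|J|$, so summing $(2/\lambda)^j$ gives (a).

Among these descendants, at most $C(s/s_J)^{1-\kappa}$ have speed below $Cs$. The long pieces with $s_J\in[2^i,2^{i+1})$ are disjoint, so there are at most $C2^i|I|$ of them. Sum over $i$ and add the contribution of generation zero. Each piece has at most one dead child, so (b) follows. ∎

For a bounded Borel function $F$ and $u$-graphs $\gamma$ of length at most one, put $F(\gamma)=\int_\gamma F\,du$ and
$$
|F|_0=\sup|F(\gamma)|,\qquad |F|_\alpha=\sup\frac{|F(\gamma)|}{|\gamma|^\alpha},\qquad [F]=\sup\frac{|F(\gamma)-F(\hat\gamma)|}{d(\gamma,\hat\gamma)^\alpha}.
$$
Here $d$ is the $C^2$ distance between graphs over the same interval. Set $\|F\|_u=|F|_\alpha+b[F]$, with $b>0$ chosen below, and define $\|F\|_s$ in the same way. Integration by parts lets us insert a weight in any of these integrals, at the cost of its supremum plus its variation.

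**Lemma 3.2.** *For $f\in\mathcal U$ there is a probability measure $\mu_f$ such that*
$$
\|\varphi\circ f^n-\mu_f(\varphi)\|_u\lesssim\vartheta^n\|\varphi\|_{C^1},\qquad \|h_{m+1}-h_m\|_s\lesssim\vartheta^m .
$$

*Proof.* Let $\mathcal K$ be either composition with $f$, tested on $u$-graphs, or $\mathcal L$, tested on $s$-graphs. We use only finitely many iterates, fixed before $\mathcal N$ is shrunk. We may thus assume that their Jacobians lie in $[1/2,2]$.

Changing variables on the pieces of generation $q$ gives
$$
\mathcal K^qF(\gamma)=\sum_J\int_{\gamma_J}Fk_J,\qquad\|k_J\|_{C^1}\le C/s_J .
$$
So $|\mathcal K^qF|_0\le C|F|_0$ by Lemma 3.1(a). If $\gamma$ is shorter than a constant depending on $q$, there are at most $2^q$ pieces. The sum is then at most $C|F|_\alpha\sum s_J^{-\varepsilon}|J|^\alpha$. By Hölder's inequality,
$$
|\mathcal K^qF|_\alpha\le C(2/\lambda)^{q\varepsilon}|F|_\alpha+C_q|F|_0 .
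$$

Now take two graphs at distance $d$. The discontinuities are transversal to them. After removing at most $C_q$ arcs of length at most $C_qd$, we can match their images over common intervals, with at most one pair for each $J$. The graph transform puts matched arcs at distance at most $C\lambda^{-q}d$. Their weights differ by at most $C_qd$ in $C^1$. Hence
$$
[\mathcal K^qF]\le C\lambda^{-q\alpha}[F]+C_q|F|_\alpha .
$$
Choose $q$ large and then $b$ small. Iterating, we obtain
$$
\|\mathcal K^{jq}F\|\le4^{-j}\|F\|+C_q|F|_0. \tag{3.1}
$$

Let $F_r$ be a mollification of $F$ at scale $r$. The class of graphs is translation invariant, so $|F-F_r|_0\le C_qr^\alpha\|F\|$. Also $\|F_r\|_{C^1}\le C_r|F|_0$. Curves in the cone equidistribute uniformly under $f_0$, so $|\mathcal K^nF_r-\int F|_0/|F|_0$ is small for $n$ large and $f$ close to $f_0$.

Choosing $r$, then $n\in q\mathbb N$, then $\mathcal N$, we can thus make $|\mathcal K^nF-\int F|_0/\|F\|$ as small as we wish. By (3.1), some iterate of $\mathcal K$ has arbitrarily small norm on functions of zero mean. Composition with $f$ fixes constants and $\mathcal L$ preserves the mean, so both estimates follow. ∎

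Integrating over horizontal segments shows that $h_m\,dp\to\mu_f$. By Lemma 3.1(a), $\mu_f$ gives no mass to $S$ or to any $s$-graph. In particular it is invariant.

Let $\mu_f(\varphi)=0$. Applying Lemma 3.2 on the pieces of generation $i$ gives $\int\varphi\circ f^i\,\varphi\circ f^{i+n}\,dp=O(\vartheta^n)$. So Birkhoff averages converge Lebesgue almost everywhere, and $\mu_f$ is physical. Its support has area at most $(\max|\det Df|)^n$ for every $n$, so it is singular.

## 4. Linear response

In this section we deduce Theorem 2.1 from Theorem 2.2. Consider a composition of $N$ maps of the family, and write $p_0=p,\dots,p_N$ for an orbit. Its domains of continuity are bounded by curves on which $p_j\in S$. By (H2), curves with different $j$ are transversal. Hence $\int\varphi(p_N)\,dp$ is $C^1$ in the $N$ parameters, and its derivatives are given by the transport formula for moving domains. In particular
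$$
\frac d{dt}\int\varphi\circ f_t^N\,dp=\sum_{n+m=N-1}R_{n,m}(t,t),\qquad R_{n,m}(t,t')=\partial_{t'}\!\int\varphi\circ f_t^n\circ f_{t'}\;h_m\,dp, \tag{4.1}
$$
where $h_m$ refers to $f_t$.

Let $V$ be any vector field that is smooth on each domain of continuity, and put $\xi_j=\partial_{t'}p_j+Dp_j\,V$. Let $\rho_j$ be the density of $p_j$, and let $\mathbf n$ be the outer normal of $M$. The transport formula and the divergence theorem give
$$
R_{n,m}=\int\big[d\varphi(\xi_N)+\varphi(p_N)\operatorname{div}V\big]dp-\sum_{j<N}\int_{\partial M}\varphi(p_N)\,\langle\xi_j,\mathbf n\rangle\,\rho_j . \tag{4.2}
$$
In the $j$-th boundary term the variable is $p_j$, which determines the orbit by injectivity.

**Lemma 4.1.** *For fixed $n$, the functions $R_{n,m}$ converge locally uniformly to $\partial_{t'}\mu_{f_t}(\varphi\circ f_t^n\circ f_{t'})$ as $m\to\infty$.*

*Proof.* Take $V=0$, so that $\xi_j=0$ for $j\le m$. Write the first integral in the variable $p_N$ and integrate along vertical segments. Each term then integrates some $\rho_j\ge0$ against a piecewise continuous function independent of $m$. These functions have boundedly many pieces and a uniform modulus of continuity. By Lemma 3.2, the integrals of $\rho_j$ over vertical segments and over arcs of $S$ converge uniformly. So $R_{n,m}$ converges uniformly. Its primitive in (4.1) converges to $\mu_{f_t}(\varphi\circ f_t^n\circ f_{t'})$, because the discontinuities have measure zero. ∎

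**Lemma 4.2.** *$|R_{n,m}(t,t)|\lesssim\vartheta^n\|\varphi\|_{C^1}$, uniformly in $m$.*

*Proof.* Write $f=f_t$, and let $f^u$ be its $u$-component. We may assume $\mu_f(\varphi)=0$ and $\|\varphi\|_{C^1}\le1$. Let $z_j$ be the $j$-th image of a horizontal line, with speed $s_j$. Decompose
$$
\partial_{t'}p_j=a_j\dot z_j+y_je_v .
$$
Both coefficients vanish for $j\le m$. We have $a_{m+1}=\partial_tf^u(z_m)/s_{m+1}$ and $y_{m+1}=O(1)$. For $j>m$,
$$
y_{j+1}=y_j\det Df(z_j)\frac{s_j}{s_{j+1}},\qquad a_{j+1}=a_j+\frac{y_j\,\partial_vf^u(z_j)}{s_{j+1}} .
$$
Take $V=-a_Ne_u$. Then $\xi_j=(a_j-a_N)\dot z_j+y_je_v=O(\lambda^{-|j-m|})$. This bounds the term $d\varphi(\xi_N)$.

Next, $\operatorname{div}V=-\sum_{m\le j<N}(a_{j+1}-a_j)'$. On each piece of generation $j+1$, the $j$-th summand has size and variation $O(\lambda^{m-j})$. By Lemmas 3.1(a) and 3.2, it contributes $O(\lambda^{m-j}\vartheta^{N-j})$.

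The $j$-th boundary term is $O(\lambda^{-|j-m|})$, because $\int_Sh_j\lesssim1$. To get a second bound, split $S$ into $O(C^q)$ arcs. On each arc we require the orbits to use the same branches, and to stay $\lambda^{-q}$-close, at all times within $q$ of $j$. The slope of $\dot z_i$ forgets its past exponentially fast. So the formulas above show that $\langle\xi_j,\mathbf n\rangle$ varies by $O(\lambda^{-cq})$ on each arc. By Theorem 2.2, the boundary term is $O(C^q\vartheta^{N-j}+\lambda^{-cq})$.

Taking $q$ to be a small multiple of $N-j$ makes this exponentially small in $N-j$. Summing the smaller of the two bounds over $j$ proves the lemma. ∎

*Proof of Theorem 2.1.* By the two lemmas, the continuous derivatives in (4.1) converge locally uniformly to the stated series. Their primitives converge to $\mu_{f_t}(\varphi)$. ∎

## 5. A nonlinear perturbation of the Arnold cat map

**Theorem 5.1.** *For every sufficiently small $a\neq0$ there is $t_0>0$ such that the maps (1.1) belong to $\mathcal U$ for $0<t<t_0$. In particular, $t\mapsto\mu_{f_t}(\varphi)$ is $C^1$ on $(0,t_0)$.*

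*Proof.* Let $A=\begin{pmatrix}1&1\\1&2\end{pmatrix}$, take orthonormal eigencoordinates $(u,v)$, and let $S=\{y=0\}$. The expanding eigenvalue is $\phi^2>2$, where $\phi$ is the golden ratio. The curves $S$, $AS$ and $A^{-1}S$ have slopes $|dv/du|$ equal to $\phi$, $\phi^{-3}$ and $\phi^5$. So (H1) and (H2) hold for small $a$.

At the origin, $f_0=A\circ(\mathrm{id}+a(2\pi y)^3e_x)$ up to terms of order five. Both coefficients of $y$ in the coordinates $(u,v)$ are nonzero, and so are both components of $e_x$. Hence the resonant monomial $u^2v$ occurs in $f_0^u$. There are no quadratic terms, so removing the nonresonant cubic terms leaves its coefficient unchanged. This is (H3).

Finally, $f_t=A(X+ty,(1-t)y)$ is an embedding of $M$ with Jacobian $1-t$. ∎

## 6. Conditional mixing

Fix $f\in\mathcal U$ and $\|\varphi\|_{C^1}\le1$. Let $z^+$ be a $u$-curve and $z^-$ an $s$-curve on the same interval $I$, with $|I|\le1$. Assume that both have speed $\asymp1$ and bounded derivatives of all orders. Put
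$$
\Phi=\mathbf 1_I\,\varphi\circ f^n\circ z^+,\qquad d\nu=\mathbf 1_I\,h_m\circ z^-\,dx .
$$
By Lemma 3.2, every interval $J$ satisfies
$$
\nu(J)\lesssim|J|^{1-\varepsilon}. \tag{6.1}
$$
Fix an even, smooth, compactly supported probability density $\chi$. Write $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$, and let $\psi=\chi_{1/2}-\chi$.

**Proposition 6.1.** *If $\varepsilon$ is small enough, then $\big|\int\Phi*\psi_\delta\,d\nu\big|\lesssim\delta^c$, uniformly in $n$ and $m$.*

*Proof of Theorem 2.2.* Assume $\mu_f(\varphi)=0$. The cases $n=0$ and $m=0$ follow from Lemma 3.2. Otherwise take $z^\pm=f^{\pm1}|_\Gamma$ on each of the boundedly many arcs of $\Gamma$ outside the gap. After removing a smooth weight by integration by parts, we must bound $\int\Phi\,d\nu$.

Write $\Phi=\Phi*\chi_\delta+\sum_{j\ge0}\Phi*\psi_{2^{-j}\delta}$. The first term is $O(\vartheta^n/\delta)$ by Lemma 3.2. The others contribute $O(\delta^c)$ in total. Take $\delta=\vartheta^{n/2}$. ∎

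In Subsections 6.1–6.3, the letter $n$ denotes an arbitrary iterate.

### 6.1. Holonomy

*We estimate the map that identifies two curves along the contracting direction.*

Extend each lifted branch of $f$ to a diffeomorphism of $\mathbb R^2$ that is $C^7$-close to the lift of $f_0$. Let $g_0,g_1,\dots$ be a sequence of such diffeomorphisms, and let $G_n=g_{n-1}\circ\dots\circ g_0$. For a $u$-curve $z$ of speed $\asymp1$, let $z_n=G_n\circ z$ have speed $s_n$, and put $D_n=\det DG_n\circ z$. For $\mathcal N$ small we have $D_n^{\pm1}\le Cs_n^\varepsilon$. By induction,
$$
DG_n\,e_v=s_0E_n\,\dot z_n+\frac{s_0D_n}{s_n}\,e_v,\qquad E_n=\sum_{i<n}\frac{D_i\,\partial_vg_i^u(z_i)}{s_is_{i+1}} . \tag{6.2}
$$
For $j\le3$, the $j$-th derivative of the $i$-th summand is at most $CD_is_i^{j-2}$. Therefore
$$
|E_n|+|E_n'|\le C,\qquad|E_n''|\le Cs_n^{1/8},\qquad|E_n'''|\le CD_ns_n . \tag{6.3}
$$
When all $g_i=f_0$ and a graph $\gamma$ is parametrized by $u$, we write $e_\gamma=E_\infty$. This is the $C^1$ function on $\gamma$ for which $e_v-e_\gamma\,\partial_u\gamma$ spans the stable direction of $f_0$.

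Let $\eta\le C$. Two $u$-curves $z,\hat z$ of speed $\asymp1$ form an *$\eta$-pair* if, for some increasing function $H_0$,
$$
\hat z\circ H_0=z+ye_v,\qquad\|y\|_{C^3}+\|(\log H_0')'\|_{C^1}\le\eta .
$$
Define $H_n$ and $y_n$ by $G_n\circ\hat z\circ H_n=z_n+y_ne_v$, and put $\tau_n=\log H_n'$. We only consider parameters at distance at least $C\|y\|_\infty$ from the endpoints.

**Lemma 6.2.** *Let $Y_n=(|y|+\eta s_n^{-1/2})D_n/s_n$.*

*(a) $|y_n|\asymp|y|D_n/s_n$, and $|y_n^{(j)}|\le CY_ns_n^j$ for $j\le3$.*

*(b) $|\tau_n-\tau_0|\le C\|y\|_{C^1}$, $\ |\tau_n'|\le C\eta s_n^{1/8}$ and $|\tau_n''|\le CY_ns_n^2$.*

*(c) The limits $H=\lim H_n$ and $\tau=\lim\tau_n$ exist, with $|H-H_n|\le C|y_n|/s_n$ and $|\tau-\tau_n|\le CY_n$. Moreover,*
$$
\tau=\tau_n-\big(y_ne_{z_n}/s_n\big)'+o(Y_n),
$$
*uniformly as $s_n\to\infty$ and $\mathcal N$ shrinks to $f_0$.*

*Proof.* For $\beta\in[0,1]$ let $z^\beta=z+\beta ye_v$, and mark its associated quantities by $\beta$. Define $X^\beta(x)$ by requiring $G_nz^\beta(X^\beta(x))$ and $z_n(x)$ to have the same $u$-coordinate. By (6.2),
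$$
\partial_\beta X^\beta=-(s_0yE_n^\beta)(X^\beta),\qquad H_n=H_0\circ X^1,\qquad y_n=\int_0^1\Big(\frac{s_0yD_n^\beta}{s_n^\beta}\Big)(X^\beta)\,d\beta ,
$$
$$
\log(X^\beta)'=-\int_0^\beta(s_0yE_n^{\beta'})'(X^{\beta'})\,d\beta' . \tag{6.4}
$$
Gronwall's inequality gives $y(X^\beta)\asymp y(x)$, and (6.4) gives $s_n^\beta(X^\beta)\asymp s_n$. The points $z^\beta(X^\beta)$ lie on a curve that is contracted for $n$ steps, so $D_n^\beta(X^\beta)\asymp D_n$.

Part (b) follows by differentiating (6.4) twice and using (6.3). For (a), use the $u$-coordinate at time $n$ as the variable. By bounded distortion, the derivatives of $X^\beta$ are then at most $C/s_n$, and those of $\log(D_n^\beta/s_n^\beta)$ are bounded. Now differentiate the formula for $y_n$.

For (c), apply the same formulas to $z_n$, $z_n+y_ne_v$ and the shifted sequence of maps. They give $H=H_n\circ\tilde X$, with $|\tilde X-x|\le C|y_n|/s_n$ and
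$$
\log\tilde X'=-\int_0^1\big(y_n\tilde E^\beta/s_n\big)'(\tilde X^\beta)\,d\beta .
$$
Here $\tilde E^\beta$ is the infinite series (6.2) for $z_n+\beta y_ne_v$, parametrized by $u$. This series converges uniformly in $C^1$, and each term depends continuously on the curve and the maps. So $\tilde E^\beta=e_{z_n}+o(1)$ in $C^1$, and the derivatives are equicontinuous. Finally, $\tau_n\circ\tilde X-\tau_n=o(Y_n)$ by (b). ∎

From now on, at each $x$ we use the branches followed by the orbit of $z(x)$. For $s$-curves we continue with $f_0^{-1}$ after death. Then $H_n$ is smooth on each piece of generation $n$.

At a time $i\le n$, the orbits of $z(x)$ and $\hat z(H_nx)$ under these branches are within $C|y(x)|\lambda^{-i}$ of each other. We call $x$ *safe* if the first orbit stays farther than this from the discontinuities. The second orbit is then a true orbit.

### 6.2. Non-concentration

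*Nonlinearity makes each holonomy rough. Dissipation prevents the stable and unstable holonomies from cancelling.*

**Lemma 6.3.** *For every $K_0$ there is $c_0>0$ with the following property. Let $\gamma:[0,1]\to\mathbb R^2$ be a $u$-curve with speed in $[1/K_0,K_0]$. Suppose that $\|m_1\|_{C^2}$, $\|m_2\|_{C^2}$, $\|1/m_1\|_\infty$ and $\|P''\|_\infty$ are at most $K_0$. Then*
$$
|m_1e_\gamma'+m_2e_\gamma+P|\ge c_0
$$
*on some interval of length $c_0$. The same holds for $s$-curves.*

*Proof.* Suppose not, and take counterexamples with $c_0\to0$. The functions $P$ are bounded at points near both endpoints, hence bounded in $C^2$. Passing to a limit gives $m_1e_\gamma'+m_2e_\gamma+P=0$, with coefficients in $C^{1,1}$. Thus $e_\gamma\in C^{2,1}$.

Parametrize $\gamma$ by $u$ and put $\gamma_n=f_0^n\circ\gamma$. Then $e_\gamma=E_n+s_n^{-2}e_{\gamma_n}$. By (6.3) and bounded distortion, the functions $e_{\gamma_n}$ are uniformly bounded in $C^{2,1}$ as functions of their own $u$-coordinate. By the inclination lemma, arcs of the curves $\gamma_n$ accumulate on a local unstable manifold of $p$. So the stable direction of $f_0$ is $C^2$ along that manifold.

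In the coordinates of (H3), write this direction as $(w(X),1)$. Invariance reads
$$
w\big(\lambda_pX+O(X^4)\big)=\lambda_p^2w(X)+\lambda_pa_pX^2+O(X^3).
$$
Comparing the terms of order two gives $a_p=0$, a contradiction. ∎

**Lemma 6.4.** *There is $\sigma>0$, independent of $f$ and $\varepsilon$, such that the following hold for $\theta\in(0,1)$.*

*(a) For an $\eta$-pair of $u$-curves, the set $\{|y|\ge\eta\theta,\ |\tau|\le\eta\theta^8\}$ has measure $\lesssim\theta^\sigma$.*

*(b) Take an $\eta$-pair of $u$-curves and an $\eta$-pair of $s$-curves on the same interval, marked $+$ and $-$. Outside the dead pieces of $\mathcal P^-(\theta^{-12})$, the set*
$$
\big\{\max|y^\pm|\ge\eta\theta,\ \ |H^+-H^-|\le\eta\theta^{22}\big\}
$$
*has measure $\lesssim\theta^\sigma$.*

*Proof.* We may assume that $\theta$ is small. We first bound the live part of
$$
B=\{\max|y^\pm|\ge\eta\theta,\ |\tau^+-\tau^-|\le\eta\theta^8\}.
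$$
Omitting the backward pair from this argument proves (a).

We cover $B$ by intervals, in stages with speeds $s=\theta^{-4}L^j\le\theta^{-5}$. Here $L$ is a large constant. At stage zero, take the live intervals of $\mathcal P^+(\theta^{-4})\vee\mathcal P^-(\theta^{-4})$ that meet $B$. To pass to the next stage, we may remove from an interval $J$ a subinterval disjoint from $B$. We then iterate both curves until their speeds reach $Ls$, and drop the dead parts.

By Lemma 3.1(b), $J$ has at most $C_1(L^{1-\kappa}+Ls|J|)$ children. We take $L$ so large that $C_1L^{-\kappa}\le1/4$ and each stage uses at least one iterate. Call $J$ *long* if $s|J|\ge1/(4C_1)$.

Put $\bar y^\pm=\sup|y^\pm|+\eta\theta^2$, with the supremum taken over the stage-zero ancestor of $J$. Put $Y^\pm=\bar y^\pm D^\pm/s$, where $D^\pm$ are the current Jacobians at the center of $J$. Call $J$ *unbalanced* if one of $Y^\pm$ exceeds the other by a large factor $K_1$.

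At every stage, $D^+/D^-$ is multiplied pointwise by at most $\max|\det Df|<1$. So a line of descent contains only $O(1)$ intervals that are not unbalanced.

Let $J$ be long and unbalanced, say with $Y^+\ge K_1Y^-$. Then $\bar y^+>3\eta\theta^2$. Indeed, otherwise $\bar y^-\ge\eta\theta$, and $Y^+/Y^-\le C\theta s^{2\varepsilon}<1$. Since $y^+$ varies by at most $C\eta\theta^4$ on the ancestor, we get $|y^+|\asymp\bar y^+$ there.

Rescale $J$ to $[0,1]$. Lemma 6.2 gives
$$
(\tau^+-\tau^-)/Y^+=m_1e_\gamma'+m_2e_\gamma+P+\text{error},\qquad|\text{error}|\le o(1)+C/K_1 .
$$
Here $P$ is the difference of the two finite-time functions $\tau_n^\pm$, divided by $Y^+$. The hypotheses of Lemma 6.3 hold with $K_0$ independent of $f$ and $K_1$. Choose $K_1$ large and $\mathcal N$ small. Then, on a subinterval of relative length $c_0$,
$$
|\tau^+-\tau^-|\ge c_0Y^+/2>\eta\theta^8 .
$$
We remove this subinterval.

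Give $J$ the weight $|J|+\zeta/s$, where $\zeta=c_0/(2C_1)$. The total weight of its children is at most
$$
|J|-|\text{removed part}|+\frac{\zeta}{4s}+C_1\zeta|J| .
$$
This is at most $1-c$ times the weight of $J$ if $J$ is not long, or is long and unbalanced. It is at most twice that weight in the remaining case, which occurs $O(1)$ times along each line of descent. The initial total weight is bounded, and there are $\asymp\log(1/\theta)$ stages. Hence the live part of $B$ has measure $\lesssim\theta^\sigma$.

For (b), let $J$ be one of the $O(\theta^{-12})$ live intervals of $\mathcal P^+(\theta^{-12})\vee\mathcal P^-(\theta^{-12})$. Let $G$ be the difference of the two finite-time holonomies on $J$. By Lemma 6.2, the functions $\tau^\pm$ and $\tau_n^\pm$ agree with constants up to $O(\eta\theta^9)$ on $J$. Also $|H^+-H^--G|\le\eta\theta^{22}$.

If $J$ contains a point with $|\tau^+-\tau^-|>\eta\theta^8$, then $|G'|\ge c\eta\theta^8$ throughout $J$. So $J$ contributes $O(\theta^{14})$ to the set in (b), and all such intervals contribute $O(\theta^2)$. The rest of that set lies in $B$. ∎

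### 6.3. Orthogonality of translates

*We show that the pattern traced by $\varphi\circ f^j$ on a curve is almost orthogonal to its translates.*

We use Bourgain's theorem in the form of [BD17, Proposition 3.2].

> For every $\sigma_1>0$ there are $k_1\in\mathbb N$ and $\epsilon_1>0$ with the following property. Let $\nu_1,\dots,\nu_{k_1}$ be probability measures on $[C_0^{-1},C_0]$, and let $|\xi|\ge1$. Suppose that $(\nu_i\times\nu_i)\{|x-x'|\le\rho\}\le C_0\rho^{\sigma_1}$ for all $i$ and all $\rho\in[|\xi|^{-1},|\xi|^{-\epsilon_1}]$. Then
> $$\Big|\int e^{2\pi i\xi x_1\cdots x_{k_1}}\,d\nu_1\cdots d\nu_{k_1}\Big|\le C(C_0,\sigma_1)\,|\xi|^{-\epsilon_1}.$$

Let $K$ be supported in $[-C,C]$, with $\|K\|_{C^1}\le C$ and $\int K=0$. Let $\Delta\ge2$. For a $u$-graph $\gamma$ with $|\gamma|\le1$, regard $F=\varphi\circ f^j|_\gamma$ as a function of $u$, extended by zero. Define
$$
Q(\gamma,j,\omega)=\frac1{\omega|\gamma|}\iint F(u)F(u')\,K\Big(\frac{u'-u}\omega-\Delta\Big)\,du\,du' .
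$$
We set $Q=0$ when $j<0$.

**Lemma 6.5.** *There is $A\ge1$, independent of $f$ and $\varepsilon$, such that $|Q(\gamma,j,\omega)|\lesssim\Delta^{-c}$ whenever $\omega\le(|\gamma|/\Delta)^A$.*

*Proof.* Assume that $\Delta$ is large, and put $w=\Delta^{-2}$. Suppose that $f^n$ maps a subarc $\gamma'$ smoothly onto a graph $\gamma''$ of length $w$. Let $s$ be the expansion at one of its points, and suppose $s\omega\le\Delta^{-4}$. The distortion is $O(w)$, so
$$
Q(\gamma',j,\omega)=Q(\gamma'',j-n,s\omega)+O(1/\Delta). \tag{6.5}
$$
This also holds if $j<n$, because $F$ is then almost constant on $\gamma'$ and $\int K=0$.

If disjoint subarcs of this kind cover all but a fraction $r$ of $\gamma$, then $Q(\gamma,j,\omega)$ is their length-weighted average, up to $O(r+1/\Delta)$. Using $\mathcal P(|\gamma|^{-1/\kappa})$ and Lemma 3.1(b), we reduce to the case $|\gamma|=w$, $\omega\lesssim\Delta^{-A}$.

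*Step 1: a random transition.* Put $s=\Delta^{2+2/\kappa}$, $s'=\omega^{-3/4}$ and $r=\Delta^{-c_1}$, where $c_1>0$ is small. The partition $\mathcal P(s)$ has $O(sw)$ pieces. Lift their images to a bounded region of the plane, and cut them along the grid $u\in r\mathbb Z$. After discarding a fraction $O(r)$, we have $\asymp sw/r$ arcs $\gamma_l$ of length $r$.

Group these arcs by generation, by base interval, by initial height to precision $r^2$, and by initial slope to precision $r$. There are $O(r^{-5})$ groups. Two arcs in one group are $Cr^2$-close in $C^0$ and $Cr$-close in $C^1$.

In each group choose a reference arc and form its partition $\mathcal P(s')$. Cut the pieces into intervals $V$ whose images $\gamma_V$ have length $w$. Discard the intervals next to the ends of pieces. Also discard those that come within $Cr^2$ of the ends of the arc, or within $Cr^2\lambda^{-i}$ of $S$ at a time $i$ before stopping. By Lemma 3.1, the discarded length is $O(r^2+w)$.

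The remaining intervals are safe. Their images in any arc $\gamma_l$ of the group, under the finite-time holonomies, are disjoint. Indeed, two points with the same image are much closer than $w$ at the earlier of their stopping times, so they lie in the same piece and coincide. By Lemma 6.2(b), these images fill $\gamma_l$ up to a fraction $O(r)$.

The subarc of $\gamma$ labelled $(l,V)$ is thus mapped onto a graph within distance $C(s')^{-1+\varepsilon}$ of $\gamma_V$. The expansion is $ss'x_{l,V}$, with $x_{l,V}\asymp1$. By Lemma 3.2, replacing this graph by $\gamma_V$ changes $Q$ by
$$
O\big((s')^{-\alpha^2}/(ss'\omega)\big)=O(r).
$$
Choose $(l,V)$ with probability equal to the relative length of its subarc. For every $\tilde\omega\asymp\omega$ we obtain
$$
Q(\gamma,j,\tilde\omega)=\mathbb E\,Q\big(\gamma_V,j_V,ss'x_{l,V}\tilde\omega\big)+O(r). \tag{6.6}
$$
The new curve and the remaining time $j_V$ depend on $V$, which includes the choice of group. They do not depend on $l$. Given $V$, the law of $l$ is comparable to the uniform law on its group.

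*Step 2: the multiplier is not concentrated.* Given $V$, draw $l$ and $l'$ independently, and let $\rho\ge\Delta^{-2}$. Parametrize $\gamma_l$ and $\gamma_{l'}$ by $s$ times the original parameter. They then form a $C$-pair. If $|x_{l,V}-x_{l',V}|\le\rho$, then $|\tau|\le C\rho$ on the interval corresponding to $V$. Apply Lemma 6.4(a) with $\theta\asymp\rho^{1/8}$. The probability that this happens while $|y|\ge C\theta$ is $O(\theta^\sigma/r)$.

It remains to count the arcs of one group that cross a given vertical segment of length $C\theta$. Pull the segment back $q\asymp\log(1/\theta)$ times, with $q$ small enough that it stays shorter than $r_0$. It splits into at most $2^q$ arcs. Each of them meets the image of a piece a bounded number of times. The relevant pieces have speed at most $Cs\lambda^{-q}$, and Lemma 3.1(b) shows that there are $O(s\lambda^{-q}w)$ of them. The count is therefore $O((2/\lambda)^qsw)=O(\theta^csw)$.

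Summing over the groups, the event $|y|<C\theta$ has probability $O(r^{-4}\theta^c)$. Hence there is $\sigma_1>0$, independent of $c_1$, such that
$$
\mathbb P\big(|x_{l,V}-x_{l',V}|\le\rho\big)\lesssim r^{-4}\rho^{4\sigma_1}.
$$
Take $k_1$ and $\epsilon_1$ from Bourgain's theorem, and set $c_1=\epsilon_1\sigma_1/12$. Apply Markov's inequality for dyadic $\rho$. Outside a set of $V$ of probability $O(r)$, the conditional probability is at most $C\rho^{\sigma_1}$ for all $\rho\in[\Delta^{-2},\Delta^{-\epsilon_1/3}]$.

*Step 3: iteration.* Apply (6.6) $k_1$ times, with nominal scales $\omega_0=\omega$ and $\omega_{i+1}=s\omega_i^{1/4}$. If $A$ is large, all these scales are below $\Delta^{-100}$. The transition laws do not depend on the earlier multipliers. So, conditionally on the sequence of labels $V$, the multipliers $x_1,\dots,x_{k_1}$ are independent.

Let $F$ be the function on the final curve, and put $x=x_1\cdots x_{k_1}$. By Plancherel's theorem, the final value of $Q$ is
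$$
\frac1w\int|\hat F(\xi)|^2\int K(a)\,e^{2\pi i\xi\omega_{k_1}(a+\Delta)x}\,da\,d\xi,\qquad\text{where }\ \frac1w\int|\hat F|^2\le1 .
$$
If $|\xi|\omega_{k_1}\notin[\Delta^{-1/2},\Delta^{1/2}]$, the inner integral is $O(\Delta^{-1/2})$. For the other $\xi$, Bourgain's theorem bounds its conditional expectation by $O(\Delta^{-\epsilon_1/2})$, except for sequences of total probability $O(r)$. ∎

### 6.4. Branching

*We show that, at some magnification, most local pictures have many close but distinct neighbors.*

We return to Proposition 6.1. Put $B_0=\max(10,2/\sigma)$ and $B=60AB_0$, and take a large integer $k\ge10(B+2)^2$. For small $\delta$ define
$$
\ell=\delta^{1/(k-10)},\quad\theta=\ell^{B_0},\quad\Lambda=\lfloor\ell^{-1/(10k)}\rfloor,\quad\omega_i=\delta\Lambda^i,\quad\eta_i=\omega_i\theta^{-23}.
$$
The *levels* are $i=0,\dots,N$, where $N$ is the last index with $\omega_N\le\ell^B$. Their number is bounded independently of $\delta$. The *windows* of level $i$ are the intervals of the grid of mesh $\ell\Lambda^{-i}$ that meet $I$.

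Call an interval $J$ of length at least $\delta/\ell$ *idle* in either of two cases: $\nu(J)=0$, or one of $f^n\circ z^+$ and $f^{-m}\circ z^-$ is smooth near $J$, with bounded length and speed $O(\ell/\delta)$. In the forward case $\Phi*\psi_\delta=O(\ell)$. In the backward case the density of $\nu$ has size and variation $O(\delta^{-\varepsilon})$, while $\Phi*\psi_\delta$ has a primitive of size $O(\delta)$. So every idle interval satisfies
$$
\Big|\int_J\Phi*\psi_\delta\,d\nu\Big|\lesssim\ell\delta^{-\varepsilon}|J| . \tag{6.7}
$$

A window is *bad* if a fixed large dilate of it is not contained in a single element of $\mathcal P^+(\Lambda^i)\vee\mathcal P^-(\Lambda^i)$. By Lemma 3.1(b), the bad windows have total length $O(\ell)$. A window is *regular* if neither it nor any of its ancestors is bad or idle. The two pieces containing a regular window are alive, and have generations $n^+\le n$ and $n^-\le m$.

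Let $W$ be regular. Lift $f^{n^+}\circ z^+$ and $f^{-n^-}\circ z^-$ so that the left endpoint of $W$ is sent into a fixed fundamental domain. Choose a point of $W$ at which the $v$-coordinate of the second curve belongs to $\ell\mathbb Z$. Use this coordinate, centered at that point, as the parameter. We obtain the *picture*
$$
Z_W=(Z_W^+,Z_W^-):[-2C\ell,2C\ell]\to\mathbb R^4 .
$$
Both curves have speed $\asymp1$, and $W$ corresponds to an interval $W^*\subset[-C\ell,C\ell]$. By Taylor's formula,
$$
Z_W(\ell x)=\sum_{j\le k}\mathbf c_jx^j+O(\ell^{k+1}),\qquad \mathbf c_j=O(\ell^j).
$$
The remainder is negligible compared with all the meshes used below.

The *coarse label* of $W$ consists of $n^\pm$ and the cube containing $(\mathbf c_0,\dots,\mathbf c_k)$ in a grid of mesh $\eta_i\ell^4$. The *fine label* is defined in the same way, with mesh $\eta_i\ell^5$. Two fine labels are *adjacent* if they have the same $n^\pm$ and their closed cubes meet.

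For $x$ in a regular window of level $i$, we define three unions of regular windows of that level:

- $\mathcal B_i(x)$, those with the same coarse label;
- $\mathcal A_i(x)$, those with the same fine label;
- $\mathcal A_i^*(x)$, those with an adjacent fine label.

The window is *branching* if $|\mathcal A_i^*|\le\Lambda^{-1/4}|\mathcal B_i|$.

**Lemma 6.6.** *The points that lie in a regular, non-branching window at every level form a set of measure $O(\Lambda^{-1/9})$.*

*Proof.* Consider the regular windows of level $i+1$ with a given fine label. Fix also the generations of their parents, for which there are $O(\log^2\delta)$ choices. The parents' curves are recovered by applying $f^{-1}$ to the first component and $f$ to the second, at most $C\log\Lambda$ times.

All these pictures follow the same branches under these maps. For $f^{-1}$ this holds because the gap has positive width. For $f$ it holds because the $s$-curves do not cross $S$ on the dilated windows, so the relevant points stay at distance at least $c\ell/\Lambda$ from $S$. Consequently the parents' curves agree to within $O(\eta_{i+1}\ell^5\Lambda^C)$ on an interval of length at least $c\ell/\Lambda$.

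There are $O(1)$ possibilities for the lifts and the grid point of the parent. Once these are fixed, extrapolation of polynomials of degree $k$ determines its coefficients to within $O(\eta_{i+1}\ell^5\Lambda^{C+k})$. For $k$ large, this is smaller than the coarse mesh. So each set $\mathcal A_{i+1}$ meets $O(\log^2\delta)$ sets $\mathcal B_i$.

The same argument shows that a parent has at most three children with a given fine label, since their base points almost coincide. Therefore
$$
|\mathcal A_{i+1}\cap\mathcal B_i|\le3|\mathcal B_i|/\Lambda .
$$

We now use an elementary fact. If $\sum_a|E_a'|\le T$, then the sets $E_a$ with $|E_a'|>\Lambda^{1/8}|E_a|$ have total measure at most $T\Lambda^{-1/8}$. It shows that, outside a set of measure $O(\Lambda^{-1/9})$, at every level
$$
|\mathcal A_{i+1}|\le\Lambda^{1/8}|\mathcal A_{i+1}\cap\mathcal B_i|,\qquad|\mathcal A_i^*|\le\Lambda^{1/8}|\mathcal A_i| .
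$$
At a non-branching level, these inequalities give $|\mathcal A_{i+1}|\le3\Lambda^{-1/2}|\mathcal A_i|$. So the remaining points of the statement satisfy $|\mathcal A_N|\lesssim\Lambda^{-N/2}\le\ell^{(k-B-11)/2}$.

The fine mesh at level $N$ is at least $\ell^{B+1}$, and $\mathbf c_j=O(\ell^j)$. So there are only $O(\ell^{-4(B+2)^2}\log^2\delta)$ fine labels at that level. By the choice of $k$, these remaining points have measure $O(\ell)$. ∎

### 6.5. Proof of Proposition 6.1

*We superpose the pictures with a common coarse label and apply the Cauchy–Schwarz inequality.*

Descend through the levels, stopping at the first window that is bad, idle or branching. By (6.1), (6.7) and Lemma 6.6, everything outside the selected branching windows contributes $O(\delta^{-\varepsilon}\Lambda^{-1/9})$.

Fix a level and a coarse class $\mathcal B$, and write $\omega=\omega_i$ and $\eta=\eta_i$. Let $Z$ be one picture of this class. Put $F^+=\varphi\circ f^{n-n^+}$ and $F^-=h_{m-n^-}$. By Lemma 3.2, $\|F^+\|_u$ and $\|F^-\|_s$ are bounded. Any two pictures of the class are $O(\eta\ell)$-close in $C^3$, so they form $\eta$-pairs on both sides.

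For a selected window $W\subset\mathcal B$, bounded distortion gives
$$
\int_W\Phi*\psi_\delta\,d\nu=p_W\int_{W^*}\big[(F^+\circ Z_W^+)*\psi_{\omega_W}\big]\,F^-\circ Z_W^-\,dx+O(\ell\delta^{-2\varepsilon}|W|). \tag{6.8}
$$
Here $\omega_W\asymp\omega$ and $0<p_W\lesssim\delta^{-\varepsilon}|W|/\ell$.

*Step 1: superposition.* Divide $[-C\ell,C\ell]$ into intervals $V$ of length $\theta^{31}$, and note that $\eta\le\theta^{37}$. Call $V$ *usable* if, for both $Z^+$ and $Z^-$, the dilate $3V$ lies in a live piece of $\mathcal P(\theta^{-30})$ whose generation does not exceed the remaining time. Apart from intervals of total length $O(\theta)$, every other $V$ corresponds to an idle interval in each window.

If $V$ is usable, then $2V$ is safe. By Lemma 6.2, the holonomies from $Z^\pm$ to $Z_W^\pm$ have the form
$$
x\mapsto x+d_W^\pm+O(\eta|V|)\quad\text{on }2V,\qquad d_W^\pm=O(\eta). \tag{6.9}
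$$
The shifts $d_W^\pm$ depend on $V$. We claim that for every interval $J\subset2V$,
$$
\Big|\int_{J+d_W^\pm}F^\pm\circ Z_W^\pm-\int_JF^\pm\circ Z^\pm\Big|\lesssim\omega\theta . \tag{6.10}
$$
To see this, match the two integrals by the finite-time holonomy and pass to the images at speed $\theta^{-30}$. There are three errors.

- The endpoints move by $O(\eta|V|)=O(\omega\theta^8)$, which costs $O((\omega\theta^8)^\alpha)$.
- The weights agree up to a factor $1+O(\eta)$. Since $F^+$ is bounded and $F^-\ge0$, this costs $O(\delta^{-2\varepsilon}\omega\theta^8)$.
- By Lemma 6.2(a), the image graphs are at distance $O(\eta\theta^{29})=O(\omega\theta^6)$. This costs $O(\delta^{-\varepsilon}(\omega\theta^6)^\alpha)$.

For $\varepsilon$ small, this proves (6.10).

Put $F=F^+\circ Z^+$ and $d_W=d_W^--d_W^+$, and define
$$
G_V(x)=\sum_{W:\,V\subset W^*}p_W\,(F*\psi_{\omega_W})(x+d_W).
$$
The intervals $V+d_W^-$ cover the part of $W^*$ not already discarded, up to errors of relative length $O(\ell)$. The convolutions are $O(1/\omega)$-Lipschitz. So we may apply (6.10) to both factors in (6.8), integrating by parts. The selected windows in $\mathcal B$ then contribute
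$$
\sum_{V\text{ usable}}\int_VG_V\;F^-\circ Z^-\,dx+O(\ell\delta^{-3\varepsilon}|\mathcal B|).
$$

Let $\Omega=\delta^{-\varepsilon}|\mathcal B|/\ell$. On an interval of length $\omega\ell$, the function $G_V$ oscillates by $O(\Omega\ell)$, and the mean of $F^-\circ Z^-$ is $O(\delta^{-2\varepsilon})$. By the Cauchy–Schwarz inequality, the contribution of $\mathcal B$ is
$$
\lesssim\ \delta^{-2\varepsilon}\Big(\ell\sum_V\int_VG_V^2\Big)^{1/2}+\ell\delta^{-3\varepsilon}|\mathcal B| . \tag{6.11}
$$

*Step 2: the translations are distinct.* Expand $G_V^2$ as a sum over pairs $(W,W')$. The windows are branching, so the pairs with adjacent fine labels have total weight $O(\Lambda^{-1/4}\Omega^2)$.

For any other pair, some Taylor coefficients differ by at least $\eta\ell^5$. By the Remez inequality for polynomials, $|Z_W-Z_{W'}|\ge\eta\ell^6$ outside a set of measure $O(\ell^{1+1/k})$.

Let $y^\pm$ and $H^\pm$ refer to the pair $(Z_W,Z_{W'})$. Our choice of parameter gives $H_0^-=\mathrm{id}$, and Lemma 6.2(c) gives $|H^\pm-H_0^\pm|\le C|y^\pm|$. So, pointwise,
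$$
|Z_W-Z_{W'}|\le C\big(\max|y^\pm|+|H^+-H^-|\big).
$$
Recall that $\theta\le\ell^{10}$ and $\theta^\sigma\le\ell^2$. By Lemma 6.4(b), the part of the usable intervals on which $|H^+-H^-|\le\eta\theta^{22}=\omega/\theta$ has measure $O(\ell^{1+1/k})$.

Composing the finite-time holonomies in (6.9), and using Lemma 6.2(c), we get $H^--H^+=d_{W'}-d_W+O(\omega\theta)$ on $V$. Hence the intervals $V$ with $|d_W-d_{W'}|\le\omega/(2\theta)$ have total length $O(\ell^{1+1/k})$.

*Step 3: orthogonality.* On the other intervals, $\Delta=|d_W-d_{W'}|/\omega$ lies between $1/(2\theta)$ and $O(\theta^{-23})$. Use the $u$-coordinate of $Z^+$ as the variable. Its distortion on $V$ is $O(\theta^{31})$. Up to an error $O(\theta|V|)$, the cross term
$$
\int_V(F*\psi_{\omega_W})(x+d_W)\,(F*\psi_{\omega_{W'}})(x+d_{W'})\,dx
$$
is then $|V|$ times a quantity $Q$ as in Lemma 6.5. The kernel is $K=\psi_{\omega_W/\omega}*\psi_{\omega_{W'}/\omega}$, and the scale is $\asymp\omega\le\theta^{60A}$. The lemma applies, so the cross term is $O(\theta^c|V|)$.

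Combining Steps 2 and 3,
$$
\sum_V\int_VG_V^2\lesssim\Omega^2\ell\,\big(\Lambda^{-1/4}+\ell^{1/k}+\theta^c\big).
$$
By (6.11), the class $\mathcal B$ contributes $O(\delta^{c-3\varepsilon}|\mathcal B|)$, where $c$ does not depend on $\varepsilon$ or $f$. We sum over the classes and over the boundedly many levels. Finally we fix $\varepsilon<c/6$, small enough for (6.10), which determines $\mathcal N$. This proves Proposition 6.1, and with it Theorems 2.2 and 2.1. ∎
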